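\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{On the parameters of the supersingular representations of $\GL_2(F)$}
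\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $F$ be a non-archimedean local field of residue
characteristic $p\geq3$. We give a normal form for all irreducible admissible
representations of $\GL_2(F)$ over $\overline\F_p$. It consists of a finite root
followed by an infinite sequence of choices. All but a bounded number of the
choices run freely through explicit towers of affine spaces. Every sequence
defines a representation, and the representation determines the sequence up to
automorphisms of its socle. This gives the complete list of the parameters that
a Breuil--Pa\v sk\=unas diagram leaves undetermined. We deduce a mass formula,
which bounds their number, and a transfer between close local fields.

\tableofcontents

\section{Introduction}

Let $p\geq3$ be a prime and $k=\overline\F_p$. Let $F$ be a non-archimedean local
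field with residue field $\F_q$ of characteristic $p$. Barthel and Livn\'e
\cite{BL} classified the irreducible admissible $k$-representations of $\GL_2(F)$
apart from the supersingular ones, and Breuil \cite{Br} classified these when
$F=\Q_p$. For $F$ unramified over $\Q_p$, Breuil and Pa\v sk\=unas \cite{BP}
attached finite diagrams $D(\rho,r)$ to a generic Galois representation $\rho$.
They showed that each diagram lies in an admissible representation whose socle
is the sum of the Diamond weights of $\rho$. Their construction passes through an
injective envelope and does not say what the resulting representations are.

Hu \cite{Hu1} discovered that the diagram need not determine the representation.
There are further parameters, of which he exhibited the first. Later work shows
that a finite description is out of reach. Supersingular representations are not
finitely presented when $F\neq\Q_p$, by Hu \cite{Hu2} in characteristic $p$ and
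by Schraen \cite{Sc} and Wu \cite{Wu} in characteristic $0$. The canonical diagram
of \cite{Hu2} is a complete invariant, but it equals the whole representation
under a Casimir condition \cite[Appendix]{Zh}. Schein \cite{Sch} and Hendel
\cite{He} computed some of the first relations that one may impose on the
universal supersingular module, and Sheth \cite{She} constructed infinite
families from cyclic diagrams. The lack of a classification is one reason why the
locality of the mod $p$ correspondence is so difficult \cite{BHHKMSS}. We consider
three questions raised by Hu's examples.

\medskip
(P1) What is the complete list of parameters of an irreducible admissible
representation?

\smallskip
(P2) Which values of the parameters come from a representation?

\smallskip
(P3) How many parameters are there?
\medskip

Let $\varpi$ be a uniformizer and put $G=\GL_2(F)/\varpi^{\Z}$. Let
$K=\GL_2(\cO_F)$, let $I\supset I_1$ be the Iwahori and pro-$p$ Iwahori subgroups,
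and let $N$ be the normalizer of $I$ in $G$. Put $G_n=K$ for $n$ even and $G_n=N$
for $n$ odd. Fix a non-zero finite-dimensional semisimple representation $\Sigma$
of $K$. Let $\cS(\Sigma)$ be the set of isomorphism classes of smooth
representations $\pi$ of $G$, equipped with an identification $\soc_K\pi=\Sigma$,
that are generated by $\Sigma$. These representations are admissible. Forgetting
the identification amounts to dividing by $\Aut_K(\Sigma)$. Every irreducible
admissible representation of $\GL_2(F)$ has an unramified twist in some
$\cS(\Sigma)$.

To $\pi\in\cS(\Sigma)$ we attach its \emph{chain}
\[
X_{-1}=0,\qquad X_0=\Sigma,\qquad X_n=\langle G_n\cdot X_{n-1}\rangle .
\]
The pair $X_{n-2}\subset X_{n-1}$ determines an explicit finite-dimensional
representation $Z_n$ of $G_n$, and $X_n=Z_n/L_n$ for a subrepresentation $L_n$.
We call the choice of $L_n$ the \emph{$n$-th step}. It is \emph{reduced} if $L_n$
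is maximal among the subrepresentations that meet $X_{n-1}$ trivially. It is
\emph{regular} if $X_{n-1}^{I_1}=X_{n-2}^{I_1}$. Abstract chains are defined in
\S\ref{ss:chains}. A \emph{root} is a finite chain which has length $0$ or whose
last step is not reduced. Let $m(\Sigma)$ be the dimension of the
$I_1$-invariants of the injective envelope of $\Sigma$.

Our main result answers (P1) and (P2).

\begin{theorem}\label{th:main}
(i) Taking the chain gives a bijection between $\cS(\Sigma)$ and the set of pairs
formed by a root and an infinite sequence of reduced steps starting from it.

(ii) There are no obstructions: every finite chain can be continued by a reduced
step.

(iii) Along any chain, all but at most $m(\Sigma)$ steps are regular. At a regular
step put $E=\soc_{G_n}X_{n-2}$. The reduced choices of $L_n$ then form a tower of
affine spaces, the first of which has direction $\Hom_{G_n}(\soc Z_n/E,E)$. The
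point $L_n$ of this tower has
\[
\sum_\tau\,[L_n:\tau]\,[E:\tau]
\]
coordinates, where $\tau$ runs through the irreducible representations of $G_n$.

(iv) Irreducibility is decided by a finite truncation. More precisely, $\pi$ is
irreducible if and only if some truncation of its chain is complete (Definition
\ref{def:complete}), and then every representation with that truncation is
irreducible. Supersingularity is decided by $X_0\subset X_1\subset X_2$.
\end{theorem}

The steps that are not regular are described in Propositions \ref{pr:even} and
\ref{pr:odd}. The next result concerns (P3). We call $\pi\in\cS(\Sigma)$
\emph{supersingular} if the Hecke operator $T$ is nilpotent on
$\Hom_K(\sigma,\pi)$ for every weight $\sigma$. For irreducible $\pi$ this is the
usual notion.

\begin{theorem}\label{th:mass}
Let $\pi\in\cS(\Sigma)$.

(i) The limit $c(\pi)=\lim_n q^{-\lfloor n/2\rfloor}\dim(X_n/X_{n-1})$ exists, and
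\[
c(\pi)+\sum_{n\geq1}q^{-\lfloor n/2\rfloor}\dim L_n=\dim\Sigma .
\]
In particular the regular steps of index at most $n$ use $o(q^{n/2})$ coordinates.

(ii) Suppose that $F$ is a finite extension of $\Q_p$ different from $\Q_p$, and
that $\pi$ is supersingular with a central character. Then $L_n\neq0$ for
infinitely many $n$. If moreover $\Sigma$ contains every weight with that central
character, then each truncation of the chain of $\pi$ is shared by $2^{\aleph_0}$
pairwise non-isomorphic members of $\cS(\Sigma)$.
\end{theorem}

The first assertion of (ii) is a translation of the theorem of Schraen and Wu.
Theorem \ref{th:main} also gives a form of the Deligne--Kazhdan principle in
natural characteristic. At level one, the underlying observation is made in
\cite[\S1]{LS}.

\begin{cor}\label{co:close}
Let $r\geq2$ and let $F'$ be a local field with an isomorphism
$\cO_F/\varpi^r\cong\cO_{F'}/\varpi'^r$ sending $\varpi$ to $\varpi'$. Then the
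chains of length at most $2r-1$ are the same for $F$ and $F'$.

In particular, let $F=\F_q((t))$, let $\pi\in\cS(\Sigma)$ be irreducible and let
$n\geq2$. For every sufficiently ramified $p$-adic field $F'$ with residue field
$\F_q$, there is an irreducible admissible representation of $\GL_2(F')$ with socle
$\Sigma$ whose chain agrees with that of $\pi$ up to $X_n$. It is supersingular if
and only if $\pi$ is.
\end{cor}

We should say what is not achieved. The classification is recursive: each tower
is computed from the preceding choices, and we have no closed formula for it. We
do not identify the sequences that occur in the cohomology of Shimura curves.
When $\Sigma$ is the sum of the Diamond weights, we do not prove that infinitely
many of the towers have positive dimension.

The proofs are elementary. Building a representation from $K$ and $N$, and the
use of injective envelopes, go back to Pa\v sk\=unas \cite{Pa} and \cite[\S9]{BP}.
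The filtration by length of words is that of Bergman's theory of coproducts
\cite{Be}. What we add is the choice of the conditions imposed at each step. The
socle is fixed on the side of $K$ and only bounded on the side of $N$, and this
makes every reduced choice extendable.

\medskip
We use the following notation. All representations are smooth and over $k$. We
write $\p=\varpi\cO_F$, $K_r=1+\varpi^rM_2(\cO_F)$ and
$\Pi=\bigl(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\bigr)$. Thus
$\Pi^2=1$ in $G$ and $N=I\sqcup I\Pi$. A \emph{weight} is an irreducible
representation of $K$. For a character $\chi$ of $I$ we put
$\chi^s=\chi(\Pi\,\cdot\,\Pi^{-1})$. If $Y$ is a representation of $I$, then
$Y^\chi$ is its $\chi$-eigenspace, so that $Y^{I_1}=\bigoplus_\chi Y^\chi$. For
$J\in\{K,N\}$ we identify $\Ind_I^JY$ with $k[J]\otimes_{k[I]}Y$. Finally,
$[Y:\tau]$ denotes a Jordan--H\"older multiplicity.

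\section{Combinatorics of representations of $K$ and $N$}

\subsection{Reminders and complements}

A non-zero representation of the pro-$p$ group $I_1$ has non-zero invariants.
Hence an $I$-equivariant map is injective as soon as it is injective on
$I_1$-invariants.

Since $p$ is odd, $N/I_1$ has order prime to $p$. Therefore $\soc_NY=Y^{I_1}$ for
every representation $Y$ of $N$. The irreducible representations of $N$ are the
$\Ind_I^N\chi$ with $\chi\neq\chi^s$, and the two extensions of each
$\chi=\chi^s$, on which $\Pi$ acts by $\pm1$.

Let $\Omega$ be an injective envelope of $\Sigma$ among smooth representations of
$K$, and put $m_\chi=\dim\Omega^\chi$. Thus $m(\Sigma)=\sum_\chi m_\chi$. Every
representation of $K$ with socle $\Sigma$ embeds in $\Omega$. It is admissible,
because $\Omega^{K_r}$ is the injective envelope of $\Sigma$ for the finite group
$K/K_r$. The next lemma is as in \cite[\S9]{BP}.

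\begin{lemma}\label{le:mult}
The restriction of $\Omega$ to $I$ is injective, and $m_\chi=m_{\chi^s}$ for all
$\chi$.
\end{lemma}

\begin{proof}
Restriction to $I$ has the exact left adjoint $\Ind_I^K$, so it preserves
injectives. By adjunction and injectivity,
\[
m_\chi=\dim\Hom_K(\Ind_I^K\chi,\Omega)
=\sum_\sigma[\Ind_I^K\chi:\sigma]\,[\Sigma:\sigma].
\]
The representations $\Ind_I^K\chi$ and $\Ind_I^K\chi^s$ have the same
Jordan--H\"older factors \cite[Lemma 2.2]{BP}.
\end{proof}

\begin{lemma}\label{le:embed}
Let $Y\subset Y'$ be finite-dimensional representations of $I$ with
$\dim Y'^\chi\leq m_\chi$ for all $\chi$. Every $I$-embedding $Y\hookrightarrow\Omega$
extends to an $I$-embedding $Y'\hookrightarrow\Omega$.
\end{lemma}

\begin{proof}
For each $\chi$, extend $Y^\chi\hookrightarrow\Omega^\chi$ to an injection
$Y'^\chi\hookrightarrow\Omega^\chi$. The resulting map on $Y'^{I_1}$ agrees with the
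given map on $Y\cap Y'^{I_1}=Y^{I_1}$. The two therefore glue to an $I$-map on
$Y+Y'^{I_1}$. By Lemma \ref{le:mult} this extends to $Y'$. The extension is
injective on $Y'^{I_1}$, hence injective.
\end{proof}

\subsection{The towers $\cC(E,Z)$}

Let $J\in\{K,N\}$. Let $Z$ be a finite-dimensional representation of $J$ and
$E\subset Z$ a semisimple subrepresentation. Define
\[
\cC(E,Z)=\{L\subset Z\text{ a $J$-subrepresentation}:\ L\cap E=0,\ \soc(Z/L)=E\}.
\]

\begin{lemma}\label{le:tower}
If $\soc Z=E$, then $\cC(E,Z)=\{0\}$. In general, $L\mapsto L\cap\soc Z$ maps
$\cC(E,Z)$ onto the set of $J$-stable complements $S$ of $E$ in $\soc Z$. This set
is an affine space under $\Hom_J(\soc Z/E,E)$, and the fibre over $S$ is
$\cC(E,Z/S)$. In particular $\cC(E,Z)$ is not empty.
\end{lemma}

\begin{proof}
If $\soc Z=E$, every non-zero subrepresentation of $Z$ meets $E$. This gives the
first assertion.

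Let $L\in\cC(E,Z)$. The projection $Z\to Z/L$ induces a map
$\soc Z\to\soc(Z/L)=E$ which is the identity on $E$. Its kernel $L\cap\soc Z$ is
therefore a complement of $E$. The complements of $E$ are the graphs over any one
of them, so they form an affine space as stated.

Fix a complement $S$. The elements of $\cC(E,Z)$ containing $S$ correspond to the
elements of $\cC(E,Z/S)$. For such an $L$, the complement $L\cap\soc Z$ contains
$S$ and so equals $S$. Surjectivity and non-emptiness follow by induction on
$\dim Z$.
\end{proof}

Thus a point $L$ of $\cC(E,Z)$ is specified by choosing a point in an affine
space, then a point in a second affine space depending on the first choice, and
so on, finitely many times. This is what we mean by a \emph{tower of affine
spaces}. The successive complements $S_1,S_2,\dots$ are the graded pieces of a
filtration of $L$. All irreducible representations of $J$ have endomorphism ring
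$k$, so the total number of coordinates of $L$ is
\begin{equation}\label{eq:coord}
\sum_i\dim\Hom_J(S_i,E)=\sum_\tau[L:\tau]\,[E:\tau].
\end{equation}

\subsection{Free extension of a partial action}

Let $J\in\{K,N\}$. Let $Y$ be a finite-dimensional representation of $J$, contained
in a finite-dimensional representation $Y'$ of $I$. Define
\[
Z_J(Y,Y')=\Ind_I^JY'\big/\ker\bigl(\Ind_I^JY\to Y\bigr).
\]

\begin{lemma}\label{le:free}
Put $Z=Z_J(Y,Y')$.

(i) There is an exact sequence $0\to Y\to Z\to\Ind_I^J(Y'/Y)\to0$.

(ii) The map $y\mapsto1\otimes y$ embeds $Y'$ in $Z$. It is $J$-equivariant on $Y$,
and its image generates $Z$.

(iii) Every $I$-map from $Y'$ to a representation of $J$ which is $J$-equivariant
on $Y$ extends uniquely to a $J$-map on $Z$.
\end{lemma}

\begin{proof}
Assertion (i) follows from the exactness of induction. The map in (ii) is the
identity on $Y$ and induces the canonical injection $Y'/Y\to\Ind_I^J(Y'/Y)$, so it
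is injective. The rest of (ii) is clear, and (iii) is Frobenius reciprocity.
\end{proof}

\section{Combinatorics of chains}

\subsection{Chains and representations}\label{ss:chains}

\begin{defn}
A \emph{chain} of length $n\leq\infty$ is a sequence of finite-dimensional
representations of $I$
\[
0=X_{-1}\subset X_0=\Sigma\subset X_1\subset X_2\subset\cdots
\]
indexed up to $n$, together with an action of $G_i$ on each $X_i$ extending that of
$I$. For $i\geq1$ we require that $X_{i-2}$ be a $G_i$-subrepresentation of $X_i$,
that $X_{i-1}$ generate $X_i$ under $G_i$, and that
\begin{itemize}
\item[(a)] $\soc_KX_i=\Sigma$ if $i$ is even;
\item[(b)] $\dim X_i^\chi\leq m_\chi$ for all $\chi$ if $i$ is odd.
\end{itemize}
Chains are taken up to isomorphisms which are the identity on $\Sigma$.
\end{defn}

Such an isomorphism is unique when it exists. Condition (a) gives an embedding
$X_i\subset\Omega$, so the inequalities in (b) hold for every $i$. In particular
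\begin{equation}\label{eq:bound}
\dim X_i^{I_1}\leq m(\Sigma)\qquad\text{for all }i.
\end{equation}

\begin{prop}\label{pr:bij}
Taking the chain is a bijection from $\cS(\Sigma)$ to the set of infinite chains.
\end{prop}

\begin{proof}
The group $G$ acts on the barycentric subdivision of the Bruhat--Tits tree with a
segment as fundamental domain. Hence $G=K*_IN$ \cite{Se}.

Let $\pi\in\cS(\Sigma)$. The spaces $X_i$ of the introduction are
finite-dimensional. They satisfy (a) because $\Sigma\subset X_i\subset\pi$, and (b)
because $\pi$ embeds in $\Omega$. Their union is stable under $K$ and $N$, so it
equals $\pi$.

Conversely, let $(X_i)$ be an infinite chain and $\pi$ its union. The even terms
give a smooth action of $K$ on $\pi$, and the odd terms give an action of $N$.
These agree on $I$, so they define a smooth action of $G$. By (a) we have
$\soc_K\pi=\Sigma$. Moreover $\Sigma$ generates $\pi$, and the chain of $\pi$ is
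$(X_i)$. The two constructions are inverse to each other.
\end{proof}

Fix a chain of length $n-1\geq0$ and put
\[
Z_n=Z_{G_n}(X_{n-2},X_{n-1}).
\]
By Lemma \ref{le:free}, any continuation $X_n$ is a quotient of $Z_n$ in a unique
way. So the continuations correspond bijectively to the $G_n$-subrepresentations
$L\subset Z_n$ such that $L\cap X_{n-1}=0$ and $Z_n/L$ satisfies (a) or (b),
according to the parity of $n$. These $L$ are the possible $n$-th steps.

\subsection{Continuation of a chain}

\begin{prop}\label{pr:even}
Let $n$ be even. The possible $n$-th steps are the $L\in\cC(\Sigma,Z_n)$ with
$L\cap X_{n-1}=0$. All of them are reduced, and there is at least one. If the step
is regular, every $L\in\cC(\Sigma,Z_n)$ is possible.
\end{prop}

\begin{proof}
The first assertion restates (a). For such an $L$, every non-zero
$K$-subrepresentation of $Z_n/L$ meets $\Sigma\subset X_{n-1}$. Hence $L$ is maximal
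among the subrepresentations meeting $X_{n-1}$ trivially.

To find one, choose a $K$-embedding $X_{n-2}\hookrightarrow\Omega$ extending the
identity of $\Sigma$. By (b) and Lemma \ref{le:embed}, it extends to an
$I$-embedding of $X_{n-1}$. By Lemma \ref{le:free}(iii), it extends further to a
$K$-map $Z_n\to\Omega$. The kernel of this map meets $X_{n-1}$ trivially, and its
image has socle $\Sigma$. So the kernel is a possible step.

Suppose that $X_{n-1}^{I_1}=X_{n-2}^{I_1}$, and let $L\in\cC(\Sigma,Z_n)$. Since
$\soc_KX_{n-2}=\Sigma$, we have $L\cap X_{n-2}=0$. Then $L\cap X_{n-1}$ has no
non-zero $I_1$-invariants, so it is zero.
\end{proof}

For odd $n$, the point is that maximality alone forces the bound (b).

\begin{prop}\label{pr:odd}
Let $n$ be odd. Put $E_0=X_{n-1}^{I_1}$ and $E=E_0+\Pi E_0\subset Z_n$.

(i) Every $N$-subrepresentation $L\subset Z_n$ that is maximal subject to
$L\cap X_{n-1}=0$ is a possible $n$-th step. In particular there is a reduced step.

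(ii) The reduced steps correspond bijectively, through $S=L\cap E$, to the pairs
$(S,L/S)$ where $S$ is an $N$-subrepresentation of $E$ maximal subject to
$S\cap E_0=0$, and $L/S\in\cC(E/S,Z_n/S)$.

(iii) If the step is regular, the reduced steps are the elements of
$\cC(X_{n-2}^{I_1},Z_n)$.

(iv) If a step is not reduced, then $X_n^{I_1}\neq X_{n-1}^{I_1}$.
\end{prop}

\begin{proof}
Let $L\subset Z_n$ be an $N$-subrepresentation with $L\cap X_{n-1}=0$, and put
$Y=Z_n/L$. Then $L$ is maximal if and only if every irreducible
$N$-subrepresentation of $Y$ meets $X_{n-1}$ non-trivially. These
subrepresentations lie in $Y^{I_1}$. So the condition is:
\begin{equation}\label{eq:ess}
\text{every irreducible $N$-subrepresentation of $Y^{I_1}$ meets $E_0$ non-trivially.}
\end{equation}
If $Y^{I_1}=E_0$, then \eqref{eq:ess} holds. This proves (iv).

Assume \eqref{eq:ess}, and let $\chi$ be a character of $I$.

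Suppose first that $\chi\neq\chi^s$, and let $0\neq v\in Y^\chi$. The subspace
$kv\oplus k\Pi v$ is an irreducible representation of $N$. Its intersection with
$E_0$ is non-zero and $I$-stable, so it contains $v$ or $\Pi v$. Hence
\[
Y^\chi=E_0^\chi\ \cup\ \Pi E_0^{\chi^s}.
\]
A vector space is not the union of two proper subspaces, so $Y^\chi$ equals
$E_0^\chi$ or $\Pi E_0^{\chi^s}$.

Suppose now that $\chi=\chi^s$. Then $Y^\chi$ is spanned by eigenvectors of $\Pi$.
Each of them spans a line stable under $N$, so it lies in $E_0$. Hence
$Y^\chi=E_0^\chi$.

In both cases $\dim Y^\chi\leq\max(m_\chi,m_{\chi^s})=m_\chi$, by Lemma
\ref{le:mult}. This proves (i).

The same computation shows that $Y^{I_1}$ is the image of $E$. Thus
$\soc_NY=E/S$ with $S=L\cap E$, which says that $L/S\in\cC(E/S,Z_n/S)$. Condition
\eqref{eq:ess} says that $S$ is maximal. Conversely, take a pair $(S,L/S)$ as in
(ii). Then $L\cap E=S$, so $L\cap E_0=0$, and therefore $L\cap X_{n-1}=0$. Moreover
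$Y^{I_1}=E/S$, and the maximality of $S$ gives \eqref{eq:ess}. This proves (ii).

At a regular step, $E_0=X_{n-2}^{I_1}$ is stable under $N$. Then $E=E_0$ and $S=0$,
which gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(i)--(iii)]
Consider an infinite chain. The integers $\dim X_n^{I_1}$ are non-decreasing, start
from $0$ at $n=-1$, and are bounded by \eqref{eq:bound}. So they increase at most
$m(\Sigma)$ times. Hence at most $m(\Sigma)$ steps fail to be regular.

By Propositions \ref{pr:even} and \ref{pr:odd}(iv), only finitely many steps fail
to be reduced. The chain therefore has exactly one truncation which is a root and
after which every step is reduced. It is the truncation at the last non-reduced
step, or the one of length $0$ if there is no such step. Together with Proposition
\ref{pr:bij}, this proves (i).

Assertion (ii) follows from Propositions \ref{pr:even} and \ref{pr:odd}(i).

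At a regular step, the reduced choices form $\cC(E,Z_n)$ with
$E=\soc_{G_n}X_{n-2}$, by Propositions \ref{pr:even} and \ref{pr:odd}(iii). Lemma
\ref{le:tower} and \eqref{eq:coord} complete the proof of (iii).
\end{proof}

\begin{rem}
The first affine space of a regular even step can be read off from Lemma
\ref{le:free}(i). For a weight $\sigma$, the multiplicity of $\sigma$ in
$\soc Z_n/\Sigma$ is the dimension of the kernel of the connecting map
\[
\Hom_I(\sigma,X_{n-1}/X_{n-2})\longrightarrow\Ext^1_K(\sigma,X_{n-2}).
\]
Each new copy of $\sigma$ must be identified with a copy inside $\Sigma$ or with
zero, and the coordinates record this identification. If $\sigma$ does not occur
in $\Sigma$, the relation is forced and carries no parameter.
\end{rem}

\subsection{A combinatorial identity}

\begin{proof}[Proof of Theorem \ref{th:mass}(i)]
Put $d_n=\dim(X_n/X_{n-1})$ and $\ell_n=\dim L_n$. By Lemma \ref{le:free}(i),
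$d_n+d_{n-1}=[G_n:I]\,d_{n-1}-\ell_n$. Since $[N:I]=2$ and $[K:I]=q+1$, this reads
\[
d_n=d_{n-1}-\ell_n\quad(n\text{ odd}),\qquad
d_n=q\,d_{n-1}-\ell_n\quad(n\text{ even}).
\]
As $d_0=\dim\Sigma$, induction gives
\[
q^{-\lfloor n/2\rfloor}d_n=\dim\Sigma-\sum_{i=1}^nq^{-\lfloor i/2\rfloor}\ell_i .
\]
The left side is non-negative and non-increasing, so it converges. This proves the
formula.

The series converges, so $\sum_{i\leq n}\ell_i=o(q^{n/2})$ by Kronecker's lemma. By
\eqref{eq:coord} and \eqref{eq:bound}, a regular step of index $i$ uses at most
$m(\Sigma)\,\ell_i$ coordinates.
\end{proof}

\section{Constructions of supersingular representations}

\subsection{Preliminaries}

For a chain of length at least $n$, let $A_n\subset\Hom_k(\Sigma,X_n)$ be the span
of the maps
\[
v\longmapsto g_n\cdots g_1g_0\,v,\qquad g_i\in G_i .
\]
These maps are defined using the chain alone, and $A_n\subset A_{n+1}$.

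\begin{defn}\label{def:complete}
A chain of length $n$ is \emph{complete} if $A_n$ contains $\End_k(\Sigma)$.
\end{defn}

Let $\sigma$ be a weight. By \cite{BL}, $\End_G(\cInd_K^G\sigma)=k[T]$, where $T$ is
supported on $K\Pi K$. It acts on $\Hom_K(\sigma,\pi)=\Hom_K(\sigma,\Sigma)$. An
irreducible admissible representation is supersingular exactly when this action is
nilpotent for one, equivalently for every, weight occurring in its socle. In
particular $T$ is not nilpotent on a character of $G$.

\begin{proof}[Proof of Theorem \ref{th:main}(iv)]
Let $\pi\in\cS(\Sigma)$ have a complete truncation. A non-zero subrepresentation of
$\pi$ contains a non-zero vector of $\Sigma$. By completeness it contains $\Sigma$,
so it equals $\pi$.

Conversely, let $\pi$ be irreducible. The division algebra $\End_G(\pi)$ embeds in
the finite-dimensional algebra $\End_K(\Sigma)$, so it equals $k$. By Jacobson's
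density theorem, each element of a basis of $\End_k(\Sigma)$ is induced by an
element of $k[G]$. Every element of $G$ is a product $g_n\cdots g_0$ with
$g_i\in G_i$, for all large $n$. Hence the truncation at $n$ is complete for large
$n$.

Finally, $T$ is supported on $K\Pi K$. Its action on $\Hom_K(\sigma,\Sigma)$
therefore involves only the action of $\Pi$ on $X_1$ and of $K$ on $X_2$.
\end{proof}

\subsection{The case $F\neq\Q_p$}

In this subsection $F$ is a finite extension of $\Q_p$ different from $\Q_p$. A
representation of $G$ is \emph{finitely presented} if it is the quotient of some
$\cInd_K^GW$, with $W$ finite-dimensional, by a finitely generated
subrepresentation. We use two results.

\begin{itemize}
\item[--] An irreducible supersingular representation is not finitely presented
(Schraen \cite{Sc} for quadratic $F$, Wu \cite{Wu} in general).
\item[--] The finitely presented representations with a given central character
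form an abelian subcategory of the smooth ones (Shotton \cite{Sho}). In particular
a finitely generated subrepresentation of one of them is finitely presented.
\end{itemize}
The second result is stated over finite fields. It extends to $k$, because the
finitely many data involved are defined over a finite subfield.

\begin{lemma}\label{le:fp}
If $L_n=0$ for all large $n$, then $\pi$ is finitely presented.
\end{lemma}

\begin{proof}
Choose an even $j\geq2$ such that $L_n=0$ for $n>j$. Let $V$ be the quotient of
$\cInd_K^GX_j$ by the subrepresentation generated by the vectors
$\Pi\otimes x-1\otimes\Pi x$, for $x\in X_{j-1}$. Then $V$ is finitely presented.

The natural map $X_j\to V$ is $K$-equivariant, and it is $N$-equivariant on
$X_{j-1}$. Since $X_n=Z_n$ for $n>j$, Lemma \ref{le:free}(iii) extends it
successively to $X_{j+1},X_{j+2},\dots$. We obtain a $G$-map $\pi\to V$. It is
inverse to the natural map $V\to\pi$, because both representations are generated
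by the image of $X_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mass}(ii)]
Being admissible, $\pi$ has an irreducible subrepresentation. This
subrepresentation is supersingular, because $T$ is nilpotent on it. By the two
results above, $\pi$ is not finitely presented. Lemma \ref{le:fp} shows that
$L_n\neq0$ for infinitely many $n$.

Now suppose that $\Sigma$ contains every weight on which $\cO_F^\times$ acts by the
central character $\zeta$ of $\pi$. Let $Y$ be any finite chain, of length at least
$2$, that extends $X_0\subset X_1\subset X_2$. We claim that $Y$ has two different
continuations of the same length.

By Theorem \ref{th:main}(ii), $Y$ extends to an infinite chain $(X'_n)$. The
corresponding representation is supersingular and has the same central character
as $\pi$. By the first paragraph and Theorem \ref{th:main}(iii), there is a regular
and reduced step $n$, beyond the length of $Y$, with $L'_n\neq0$. Put
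$E=\soc_{G_n}X'_{n-2}$. Then $\soc Z'_n\neq E$ by Lemma \ref{le:tower}, and
$\cO_F^\times$ acts on $Z'_n$ by $\zeta$. To prove the claim, it suffices to show
that $E$ contains every irreducible representation of $G_n$ on which
$\cO_F^\times$ acts by $\zeta$. Indeed, the first affine space of the tower then has
positive dimension.

For $n$ even this is the hypothesis on $\Sigma$. For $n$ odd, $E$ contains
$\Sigma^{I_1}$, and hence every character $\chi$ of $I$ extending $\zeta$. This
settles the case $\chi\neq\chi^s$. If $\chi=\chi^s$, then $\chi$ extends to a
character of $K$, which occurs in $\Sigma$ on a line $kv$. If $\Pi$ acted on
$E^\chi$ by a scalar, then $kv$ would be stable under $G$, contradicting the
nilpotence of $T$. So both extensions of $\chi$ to $N$ occur in $E$. This proves
the claim.

By the claim and Theorem \ref{th:main}(ii), each truncation of the chain of $\pi$
is shared by at least $2^{\aleph_0}$ infinite chains. There are no more, since $k$
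is countable. The group $\Aut_K(\Sigma)$ is countable, so these chains give
$2^{\aleph_0}$ isomorphism classes of representations.
\end{proof}

The hypothesis on $\Sigma$ can be met. Take a direct sum of irreducible admissible
supersingular representations, one containing each weight with central character
$\zeta$; these exist by \cite{Pa}.

\subsection{Close local fields}

\begin{proof}[Proof of Corollary \ref{co:close}]
For $i\geq1$ put
\[
J_i=K_i\cap\Pi K_i\Pi^{-1}=
\begin{pmatrix}1+\p^i&\p^i\\ \p^{i+1}&1+\p^i\end{pmatrix}.
\]
This group is normal in $N$, and $K_{i+1}\subset J_i\subset K_i$. The group $K_1$
acts trivially on $X_0$. If $K_i$ acts trivially on $X_{2i-2}$, then $J_i$ acts
trivially on $X_{2i-1}$, and hence $K_{i+1}$ acts trivially on $X_{2i}$. A chain of
length at most $2r-1$ therefore involves only the finite groups $K/K_i$ and $N/J_i$
for $i\leq r$, together with the maps
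\[
I/J_i\to K/K_i\quad(i\leq r),\qquad I/K_{i+1}\to N/J_i\quad(i<r).
\]

Write an element of $I$ as
$\bigl(\begin{smallmatrix}a&b\\ \varpi c&d\end{smallmatrix}\bigr)$. Its class modulo
$J_i$ is given by $(a,b,c,d)$ modulo $\p^i$. The group law is polynomial in these
coordinates and $\varpi$, and $\Pi$ acts by $(a,b,c,d)\mapsto(d,c,b,a)$. So all the
groups and maps above depend only on the pair $(\cO_F/\varpi^r,\varpi)$. By the
proof of Lemma \ref{le:mult}, the integers $m_\chi$ depend only on $\Sigma$ and
$\F_q$. Hence the chains of length at most $2r-1$ correspond. The correspondence
preserves completeness and the action of $T$.

Let $F=\F_q((t))$. Choose $r$ such that $2r-1\geq n$ and such that the truncation of
$\pi$ at $2r-1$ is complete. If $F'$ has residue field $\F_q$ and ramification index
at least $r$, then $\cO_{F'}/\varpi'^r\cong\F_q[t]/t^r$ with $\varpi'\mapsto t$.
Transfer the truncation to $F'$ and continue it by Theorem \ref{th:main}(ii). By
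Theorem \ref{th:main}(iv), the resulting representation has the required
properties.
\end{proof}

\subsection{Conclusion}

We return to the setting of \cite{Hu1}. Let $F=\Q_{p^f}$ and let $\rho$ be
irreducible and generic, normalized so that $p$ acts trivially on the diagrams. Let
$\Sigma$ be the sum of the Diamond weights of $\rho$. It is multiplicity free, so
$\Aut_K(\Sigma)$ is a torus.

The representations associated with $D(\rho,r)$ are irreducible
\cite[Theorem 19.10]{BP}, so they are generated by $\Sigma$. Conversely, a member of
$\cS(\Sigma)$ that contains $D(\rho,r)$ is generated by this diagram. The diagram is
finite-dimensional, so it lies in $\pi$ exactly when it lies in some truncation of
the chain of $\pi$. Theorem \ref{th:main} now gives the following.

\begin{cor}
Up to the action of the torus $\Aut_K(\Sigma)$, the representations associated with
$D(\rho,r)$ correspond bijectively to the infinite chains having a truncation that
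contains $D(\rho,r)$. Once such a truncation is fixed, every sequence of reduced
steps defines an irreducible admissible supersingular representation associated
with $D(\rho,r)$.
\end{cor}

Hu's pairs of non-isomorphic representations are thus two chains that contain the
same diagram and differ at some step. Every other such phenomenon is also recorded
by the root and the sequence $(L_n)$.

The construction is effective. A finite chain is defined over a finite field
$k_0\supset\F_q$, and the proofs of Propositions \ref{pr:even} and \ref{pr:odd} are
valid over $k_0$. Each step then has finitely many $k_0$-rational choices, which can
be listed by linear algebra over a finite group. Start from a complete chain with
nilpotent $T$ and take the first reduced choice at every step. This produces an
irreducible admissible supersingular representation with a basis in which the
action of $G$ is given by an algorithm.

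\begin{thebibliography}{BHH+}
\bibitem[BL]{BL} L. Barthel, R. Livn\'e, \emph{Irreducible modular representations of
$\GL_2$ of a local field}, Duke Math. J. 75 (1994).
\bibitem[Be]{Be} G. Bergman, \emph{Modules over coproducts of rings}, Trans. Amer.
Math. Soc. 200 (1974).
\bibitem[Br]{Br} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et
$p$-adiques de $\GL_2(\Q_p)$, I}, Compositio Math. 138 (2003).
\bibitem[BHH+]{BHHKMSS} C. Breuil, F. Herzig, Y. Hu, K. Kozio\l, S. Morra,
B. Schraen, S. W. Shin, \emph{To be or not to be local}, arXiv:2606.28818.
\bibitem[BP]{BP} C. Breuil, V. Pa\v sk\=unas, \emph{Towards a modulo $p$ Langlands
correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[He]{He} Y. Hendel, \emph{On the universal mod $p$ supersingular quotients for
$\GL_2(F)$ over $\overline\F_p$ for a general $F/\Q_p$}, arXiv:1506.08050.
\bibitem[Hu1]{Hu1} Y. Hu, \emph{Sur quelques repr\'esentations supersinguli\`eres de
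$\GL_2(\Q_{p^f})$}, J. Algebra 324 (2010).
\bibitem[Hu2]{Hu2} Y. Hu, \emph{Diagrammes canoniques et repr\'esentations modulo $p$
de $\GL_2(F)$}, J. Inst. Math. Jussieu 11 (2012).
\bibitem[LS]{LS} D. Le, M. Singh, \emph{On the existence of nonadmissible irreducible
smooth representations of $p$-adic $\GL_n$}, arXiv:2611.05552.
\bibitem[Pa]{Pa} V. Pa\v sk\=unas, \emph{Coefficient systems and supersingular
representations of $\GL_2(F)$}, M\'em. Soc. Math. France 99 (2004).
\bibitem[Sch]{Sch} M. Schein, \emph{On the universal supersingular mod $p$
representations of $\GL_2(F)$}, J. Number Theory 141 (2014).
\bibitem[Sc]{Sc} B. Schraen, \emph{Sur la pr\'esentation des repr\'esentations
supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. 704 (2015).
\bibitem[Se]{Se} J.-P. Serre, \emph{Arbres, amalgames, $\mathrm{SL}_2$},
Ast\'erisque 46 (1977).
\bibitem[She]{She} M. Sheth, \emph{On irreducible supersingular representations of
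$\GL_2(F)$}, arXiv:2210.07283.
\bibitem[Sho]{Sho} J. Shotton, \emph{On the category of finitely presented mod $p$
representations of $\GL_2(F)$}, arXiv:1710.06003.
\bibitem[Wu]{Wu} Z. Wu, \emph{A note on presentations of supersingular representations
of $\GL_2(F)$}, Manuscripta Math. 165 (2021).
\bibitem[Zh]{Zh} J. Zhao, \emph{Ramified tori and Gelfand--Kirillov dimension of mod $p$
representations}, with an appendix by Y. Hu, arXiv:2611.04350.
\end{thebibliography}

\end{document}
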